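\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{A relative Ehrenpreis theorem and covers of real curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\emph{2020 Mathematics Subject Classification:} Primary 30F60, Secondary 30F50, 20H10.}
\keywords{Ehrenpreis conjecture, real algebraic curves, good pants, quasiconformal maps}

\begin{document}

\begin{abstract}
We prove that a $K$-quasiconformal conjugacy between finitely generated subgroups of two cocompact discrete groups of isometries of the hyperbolic plane extends to a $(K+\eps)$-quasiconformal conjugacy between subgroups of finite index. Rotations and reflections are allowed. As an application, we obtain the analogue of the Ehrenpreis conjecture for real algebraic curves, and more generally for closed Riemann surfaces with an action of a finite group.
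\end{abstract}

\maketitle

\section{Introduction}

\subsection{Result}
We show that any two real algebraic curves of genus at least two have connected unramified real covers that are related by an equivariant quasiconformal map of dilatation arbitrarily close to $1$. If both curves have real points, the covers can be chosen to have real points. The same holds for actions of any finite group, and we determine exactly which kinds of fixed points can be retained (Theorem \ref{thm:equivariant}).

These statements follow from an extension theorem (Theorem \ref{thm:main}). It says that a quasiconformal conjugacy between finitely generated subgroups of two cocompact groups extends to subgroups of finite index, with an arbitrarily small increase of the dilatation.

\subsection{Motivation and background}
Ehrenpreis \cite{Ehr} conjectured that any two closed Riemann surfaces of genus at least two have finite unramified covers which are arbitrarily close in the Teichm\"uller metric. This was proved by Kahn and Markovic \cite{KM15}, and Luo \cite{Luo} has since bounded the degrees of the covers. In the notation of this paper, it is the case of the trivial subgroup.

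\subsubsection{Real curves}
A real curve is a closed Riemann surface with an antiholomorphic involution. The theorem of Kahn and Markovic gives covers to which the involutions need not lift. One can make the involution lift on one side by passing to a further cover, but this does not make the quasiconformal map equivariant. The real version asks for a conjugacy that matches prescribed reflections or glide reflections in the two groups. We are not aware of an earlier treatment of this question, or of the equivariant and relative versions. We consider compact surfaces only, and we give no bounds on degrees.

\subsubsection{Covers containing a given piece}
By Scott's theorem \cite{Sco}, an immersed subsurface with geodesic boundary embeds in a finite cover. We have to carry out such a completion in two surfaces at once, with the same combinatorics and almost the same geometry.

Bowen \cite{Bow} proposed building covers from immersed pairs of pants, and the method was developed in \cite{KM12,KM15}. In dimension three, Liu and Markovic \cite{LM} constructed such surfaces with prescribed boundary, and Sun \cite{Sun} used them to realize prescribed complexes in finite covers. Our input is the equidistribution and the homology of good pants from \cite{KM15}. We add a closing result for \emph{pairs} of good pants (Proposition \ref{prop:closing}) and a way of inserting arbitrary orbifold pieces. The ladders used for the latter are modelled on the hamster wheels of Kahn and Wright \cite{KW}.

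\subsection{Organization of this paper}
Section \ref{sec:pairs} introduces quasiconformal pairs and the tools for enlarging them and estimating their dilatation. Section \ref{sec:pants} recalls the results on good pants, proves the closing result and describes the geometry of the building blocks. The extension theorem is stated and proved in Section \ref{sec:main}. Section \ref{sec:real} applies it to finite group actions and real curves.

\section{Quasiconformal pairs and correspondences}\label{sec:pairs}

Let $\HH$ be the hyperbolic plane. We fix two cocompact discrete groups $\Gamma,\Gamma'$ of isometries of $\HH$. They may contain torsion and orientation-reversing elements. We also fix torsion-free, orientation-preserving normal subgroups $\Gamma_0,\Gamma_0'$ of finite index, and we put
\[
O=\HH/\Gamma,\qquad O'=\HH/\Gamma',\qquad S=\HH/\Gamma_0,\qquad S'=\HH/\Gamma_0'.
\]
Maps to $O$ and $O'$ are meant in the orbifold sense. Mirrors are not counted as boundary. Quasiconformal maps preserve orientation.

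\begin{definition}
A \emph{$K$-pair} $(\Lambda,h)$ consists of a finitely generated subgroup $\Lambda\subset\Gamma$ and a $K$-quasiconformal homeomorphism $h$ of $\HH$ with $h\Lambda h^{-1}\subset\Gamma'$. A pair $(\Lambda_1,h_1)$ \emph{extends} $(\Lambda,h)$ if $\Lambda\subset\Lambda_1$ and $h_1\lambda h_1^{-1}=h\lambda h^{-1}$ for all $\lambda\in\Lambda$.

The pair is \emph{closed} if $\Lambda$ has finite index in $\Gamma$, and \emph{open} otherwise. An open pair is \emph{tame} if $h$ is conformal outside a set that is compact modulo $\Lambda$.
\end{definition}

For a closed pair, $h\Lambda h^{-1}$ has finite index in $\Gamma'$. For an open pair, the domain of discontinuity $\Omega(\Lambda)$ is dense in $\partial\HH$, and $(\HH\cup\Omega(\Lambda))/\Lambda$ is compact.

\begin{lemma}\label{lem:tame}
Let $(\Lambda,h)$ be an open $K$-pair and let $K_1>K$. Then $(\Lambda,h)$ is extended by a tame $K_1$-pair with the same group.
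\end{lemma}

\begin{proof}
Let $\Phi$ be the projection from $\Lambda$-invariant Beltrami coefficients to the reduced Teichm\"uller space of $\Lambda$, see \cite{Ear}. This is the finite-dimensional manifold of quasiconformal deformations of $\Lambda$ up to conjugation by orientation-preserving isometries. For elementary $\Lambda$ it is a point or a half-line. The map $\Phi$ is a submersion. It is continuous under almost everywhere convergence of coefficients whose norms stay away from $1$.

Let $\mu$ be the coefficient of $h$. Cotangent vectors are holomorphic quadratic differentials, so they are detected by Beltrami differentials with compact support in $\HH/\Lambda$. Hence $d\Phi_\mu$ is an isomorphism on some finite-dimensional space $V$ of such differentials. As the compact set $E$ exhausts $\HH/\Lambda$, the maps $v\mapsto\Phi(\mu 1_E+v)$ converge to $v\mapsto\Phi(\mu+v)$, uniformly on a small ball in $V$. By a degree argument, $\Phi(\mu1_E+v)=\Phi(\mu)$ for some $E$ and some arbitrarily small $v$. Take the suitably normalized map with coefficient $\mu1_E+v$.
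\end{proof}

We will often use the following consequence of mixing.

\begin{lemma}[Connection lemma, {\cite[Lemma 3.1]{KM15}}]\label{lem:conn}
Let $\delta>0$ and let $T$ be large in terms of $S$ and $\delta$. For any two unit tangent vectors $u,v$ of $S$, there is a geodesic segment between their base points whose length is within $\delta$ of $T$, and whose initial and terminal directions are within $\delta$ of $u$ and $v$.
\end{lemma}

The next construction is a Klein--Maskit combination, performed in $\Gamma$ and $\Gamma'$ at the same time.

\begin{construction}\label{con:plumb}
Let $(\Lambda_v,h_v)$ be finitely many tame pairs and let $\delta>0$. A \emph{link} from $v$ to $w$ consists of two \emph{ends} $\xi\in\Omega(\Lambda_v)$ and $\zeta\in\Omega(\Lambda_w)$, of one of the following kinds.
\begin{enumerate}
\item[(a)] Both ends have trivial stabilizer. In this case we also prescribe a coset of $\Gamma_0$ in $\Gamma$ and a coset of $\Gamma_0'$ in $\Gamma'$, which both preserve or both reverse orientation.
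\item[(b)] The pair $(\Lambda_w,h_w)$ is a second copy of $(\Lambda_v,h_v)$, and $\xi,\zeta$ are the endpoints of the axis of a reflection $r\in\Lambda_v$.
\end{enumerate}
Suppose we are given finitely many links that form a connected graph, with all ends in different orbits.

Fix $o\in\HH$. For each link and each large $T$, choose $\gamma\in\Gamma$ such that
\[
d(o,\gamma o)=T+O(1),\qquad \gamma o\to\xi,\qquad \gamma^{-1}o\to\zeta\qquad(T\to\infty).
\]
In case (a), Lemma \ref{lem:conn} provides such elements in the prescribed coset. In case (b), the axis of $r$ covers a closed geodesic of $S$, and we take translations along it. Choose $\gamma'\in\Gamma'$ in the same way for the points $h_v(\xi)$ and $h_w(\zeta)$.

Take upper half-plane coordinates $z$ and $z_*$ that vanish at $\xi$ and $\zeta$. Depending on whether it preserves orientation, $\gamma$ is given by
\[
(z-p)(z_*-q)=-\tau\qquad\text{or}\qquad(z-p)(\bar z_*-q)=\tau .
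\]
Here $p,q$ are real and tend to $0$, and $\log\tau=-T+O(1)$. In case (b), we let the axis of $r$ be the imaginary axis, so that $p=q=0$. Remove from the orbifolds $\HH/\Lambda_v$ the images of the half-discs $|z-p|<\sqrt\tau$ and $|z_*-q|<\sqrt\tau$, and glue along the semicircles by $\gamma$. The result is a complete connected orbifold with a local isometry to $O$. It is therefore a cover $\HH/\Lambda_1$ of $O$. Do the same for $\Gamma'$, with parameters $p',q',\tau'$.

Since $h_v$ is tame, the coordinate at $h_v(\xi)$ can be chosen so that $h_v(z)=z+O(z^2)$. Using a cutoff function on $|z|\le\rho$, we change $h_v$ into $z\mapsto z+p'-p$ on $|z-p|\le\rho/2$. On $\sqrt\tau\le|z-p|\le\rho/2$, we then replace this translation by the map that preserves the argument, is affine in $\log|z-p|$, and takes the radii $\sqrt\tau,\rho/2$ to $\sqrt{\tau'},\rho/2$. We do the same at $\zeta$. In case (b), the modifications are chosen to respect the reflections.

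If $\rho$ is small and $T$ is then large, the modified parts are $(1+\delta)$-quasiconformal. The modified maps agree along the semicircles, so they define an open pair $(\Lambda_1,h_1)$. It can be normalized to extend any one of the given pairs.
\end{construction}

The last two lemmata of this section compare quasiconformal maps with approximate isometries.

\begin{lemma}\label{lem:near}
Given $K\ge1$ and $\eta>0$, there are $\delta,D>0$ with the following property. Let $h$ be a $K$-quasiconformal homeomorphism of $\HH$ that is $(1+\delta)$-quasiconformal on the ball $B(x,D)$. Then $h$ is within $\eta$ of an isometry on $B(x,3)$. Moreover, for each geodesic $\beta$ through $x$, the point $h(x)$ is within $\eta$ of the geodesic with endpoints $h(\partial\beta)$.
\end{lemma}

\begin{proof}
Normalize so that $x=h(x)=o$. Such $K$-quasiconformal maps form a compact family for uniform convergence on the closed disc. As $\delta\to0$ and $D\to\infty$, every limit is conformal, hence an isometry.
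\end{proof}

\begin{definition}
A \emph{correspondence} is a subset $Z\subset\HH\times\HH$ that projects onto both factors. It is \emph{$(c,\eta)$-isometric at} $(x,x')\in Z$ if all $(y,y')\in Z$ satisfy
\[
d(x,y)\le c\ \Longrightarrow\ d(x',y')\le d(x,y)+\eta,
\]
as well as the same implication with the two factors exchanged.
\end{definition}

\begin{lemma}\label{lem:DE}
Given $K>1$ and $c>0$, there is $\eta>0$ with the following property. Let $\theta$ be an isomorphism between two groups of isometries of $\HH$. Let $Z$ be a correspondence that is invariant under the graph of $\theta$ and $(c,\eta)$-isometric everywhere. Then $\theta$ is induced by a homeomorphism of $\HH$, possibly reversing orientation, of dilatation at most $K$.
\end{lemma}

\begin{proof}
Subdividing geodesics shows that $Z$ is a $(1+\eta/c,\eta)$-quasi-isometry. It therefore induces an equivariant homeomorphism $g$ of $\partial\HH$. The Douady--Earle extension of $g$ is a diffeomorphism of $\HH$. It is natural with respect to all isometries, and its derivative at $o$ depends continuously on $g$ in the uniform topology \cite{DE}.

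To estimate the dilatation at $x$, choose $(x,x')\in Z$ and move both points to $o$. As $\eta\to0$, correspondences normalized in this way subconverge to isometries. Their boundary maps converge uniformly by the Morse lemma. Hence the dilatation at $x$ tends to $1$, uniformly in $Z$ and $x$.
\end{proof}

\section{Good pants, crowns and gluing}\label{sec:pants}

In this section, $\eps>0$ is small and $R$ is large in terms of $\eps$, $S$ and $S'$.

\begin{definition}
A \emph{good curve}, or \emph{$\eps$-good curve}, is an oriented closed geodesic in $S$, not necessarily primitive, whose length is within $2\eps$ of $2R$. We write $-\gamma$ for the reverse of $\gamma$.

A \emph{good pair of pants} $\Pi$ is a hyperbolic pair of pants, isometrically immersed in $S$, whose three cuffs are good curves. The cuffs are oriented so that $\Pi$ lies on their left, and they are labelled by $\Z/3$. The \emph{foot} on the $i$-th cuff is the endpoint of the seam leading to the $(i+1)$-st cuff.

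A \emph{side} is a good curve with a marked point. Thus a good pair of pants has three sides. Two sides $(\gamma,x)$ and $(-\gamma,y)$ \emph{fit} if $y$ is obtained by moving $x$ along $\gamma$ by a distance $s$ with $|s-1|<\eps/R$. We call $s$ the \emph{shear}.
\end{definition}

Marked points lie on the circle that parametrizes $\gamma$. If $\gamma$ is a proper power, a cuff can be identified with this circle in several ways. In that case any identification may be used for fitting, and measures of feet are averaged over all of them.

\begin{theorem}[Kahn--Markovic]\label{thm:KM}
For all sufficiently large $R$, the following hold.
\begin{enumerate}
\item[(a)] Every null-homologous sum of $(\eps/300)$-good curves is the boundary of a rational combination of good pants. Here the reverse of a curve is identified with its negative.
\item[(b)] There are weights $\mu(\Pi)>0$ on all good pants, numbers $m_\gamma=m_{-\gamma}>0$ for all good curves, and $\rho=o(1/R)$ with the following property. For each $\gamma$ and $i$, consider the $i$-th feet of the pants with $i$-th cuff $\gamma$, weighted by $\mu$. This measure can be transported to $m_\gamma$ times arc length, moving points by at most $\rho$.
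\end{enumerate}
\end{theorem}

Part (a) is the theorem on good pants homology in \cite[Section 3]{KM15}. Part (b) is \cite[Theorem 2.3]{KM15}, with each weight divided equally among the six labellings. Positivity comes from the construction in \cite[Section 3]{KM15}, where $\mu$ is obtained from the counting measure by a correction of size $o(1)$ on each pair of pants.

Call two good curves \emph{adjacent} if they are oriented cuffs of one good pair of pants. A connectedness statement similar to the following is used in dimension three in \cite{LM}.

\begin{lemma}\label{lem:connected}
The adjacency graph on good curves is connected. Moreover, every null-homologous sum of good curves bounds a rational combination of good pants.
\end{lemma}

\begin{proof}
Let $u,v$ be unit tangent vectors of $S$. Let $\alpha_0,\alpha_1,\alpha_2$ be geodesic segments between their base points. Call this triple \emph{$\delta$-adapted} to $(u,v)$ if, up to errors less than $\delta$,
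\begin{itemize}
\item the lengths are $R$, $R$ and $R+\log4$;
\item the initial directions are $u$ rotated by $0$, $\pi$ and $\pi/2$;
\item the terminal directions are $v$ rotated by $0$, $-\pi$ and $-\pi/2$.
\end{itemize}
Such triples exist by Lemma \ref{lem:conn}. The cyclic orders at the two vertices are opposite, so the triple is the spine of an immersed pair of pants \cite[Section 3.1]{KM15}. Straightening a right angle between long segments reduces the length by $\log2+o(1)$. Hence the cuffs have length $2R+O(\delta)$. Fix $\delta<\eps/300$ so small that these pants are good.

Replacing one segment leaves one oriented cuff unchanged. So the cuffs of all triples adapted to $(u,v)$ lie in one component of the graph. A $\delta/10$-adapted triple becomes $\delta$-adapted to any nearby pair of vectors after sliding its endpoints. The component is therefore locally constant in $(u,v)$, and hence constant.

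Now let $\gamma$ be a good curve of length $2l$. Use its two halves as $\alpha_0$ and $\alpha_1$. Take $\alpha_2$ on the left of $\gamma$, almost perpendicular at both ends, and of length almost $2R-l+\log4$. If the errors are small enough, we obtain a good pair of pants with cuff $\gamma$ whose other two cuffs are $\delta/2$-good. The halves of a $\delta/2$-good curve belong to a $\delta$-adapted triple, so $\gamma$ lies in the component found above. The same pair of pants reduces the second claim to Theorem \ref{thm:KM}(a).
\end{proof}

\begin{definition}
A \emph{double side} consists of a side in $S$ and a side in $S'$. A \emph{double pair of pants} consists of a good pair of pants in $S$ and one in $S'$. Matching the labels gives it three double sides. Two double sides \emph{fit} if they fit both in $S$ and in $S'$.
\end{definition}

\begin{proposition}\label{prop:closing}
Let $B$ be a finite family of double sides with underlying curves $(\gamma_b,\gamma_b')$. Assume that $\sum\gamma_b$ and $\sum\gamma_b'$ are null-homologous. Then there are $M\ge1$ and a finite family of double pants whose double sides, together with $M$ copies of $B$, can be divided into fitting pairs.
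\end{proposition}

\begin{proof}
Consider the real vector space generated by the pairs $(\gamma,\gamma')$ of good curves, with the relations $(-\gamma,-\gamma')=-(\gamma,\gamma')$. Each double pair of pants has a boundary in this space. We first show that $\sum_b(\gamma_b,\gamma_b')$ is a combination of such boundaries.

Let $\Psi$ be a linear form that vanishes on all of them. Exchanging two labels in the second member of a double pair of pants gives
\[
\Psi(\gamma_1,\gamma_1')-\Psi(\gamma_2,\gamma_1')=\Psi(\gamma_1,\gamma_2')-\Psi(\gamma_2,\gamma_2')
\]
whenever $\gamma_1,\gamma_2$ are adjacent and $\gamma_1',\gamma_2'$ are adjacent. Both adjacency graphs are connected, so $\Psi(\gamma,\gamma')=\psi(\gamma)+\psi'(\gamma')$ for some functions $\psi,\psi'$.

By the defining relations, $\psi(\gamma)+\psi(-\gamma)=-\psi'(\gamma')-\psi'(-\gamma')$ is constant. After moving a constant from $\psi$ to $\psi'$, both functions are odd. Next, $\psi(\partial\Pi)=-\psi'(\partial\Pi')$ is independent of $\Pi$ and $\Pi'$. Since $m_\gamma=m_{-\gamma}$, we have $\sum\mu(\Pi)\psi(\partial\Pi)=0$, so this common value is zero. By Lemma \ref{lem:connected}, $\psi$ and $\psi'$ vanish on null-homologous sums. Thus $\Psi$ vanishes on $\sum_b(\gamma_b,\gamma_b')$, as claimed.

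Choose a combination $\kappa$ of double pants with boundary $-\sum_b(\gamma_b,\gamma'_b)$. For small $t\ge0$, give each member of $B$ the weight $t$, and each double pair of pants the positive weight
\[
\mu(\Pi)\mu'(\Pi')+t\kappa(\Pi,\Pi').
\]
Fix $(\gamma,\gamma')$ and equip the torus $\gamma\times\gamma'$ with the maximum metric. Let $\nu_t^+$ be the weighted measure of the marked points of the double sides over $(\gamma,\gamma')$, translated by $(1,1)$. Let $\nu_t^-$ be the corresponding measure over $(-\gamma,-\gamma')$, without translation. These measures have the same total mass. By Theorem \ref{thm:KM}(b), both $\nu_0^+$ and $\nu_0^-$ can be transported to the same positive multiple $\lambda$ of area, moving points by at most $\rho$.

Let $A$ be a nonempty subset of the finite set that supports the measures $\nu_t^+$. Write $A_\rho$ for its closed $\rho$-neighbourhood. If $A_\rho$ is not the whole torus, then
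\[
\nu_0^+(A)\le\lambda(A_\rho)<\lambda(A_{2\rho})\le\nu_0^-(A_{3\rho}).
\]
Hence $\nu_t^+(A)\le\nu_t^-(A_{3\rho})$ for small $t$. If $A_\rho$ is the whole torus, this inequality holds because the total masses agree. There are finitely many $\gamma,\gamma'$ and $A$, so one value $t>0$ works for all of them.

As $3\rho<\eps/R$, Hall's marriage theorem gives a fractional matching of the weighted double sides into fitting pairs. The weights and the matching form a nonnegative solution of a homogeneous linear system with integer coefficients, and $t>0$. Such a system also has a nonnegative integer solution with $t>0$.
\end{proof}

We turn to the geometry of the pieces. A map between two segments or circles is called \emph{linear} if it multiplies arc length by a constant. Fix $a_0\in(0,1)$.

\begin{lemma}\label{lem:hex}
Given $\eta>0$, there is $\delta>0$ with the following property. Let two right-angled hexagons have alternate sides $d_1,d_2,d_3$ and $d_1',d_2',d_3'$, with $|\log(d_i/d_i')|<\delta$. Assume that $d_1,d_2<\delta$, and that $d_3<\delta$ or $d_3\in[a_0,1]$. Then there is a $(1+\eta)$-bilipschitz homeomorphism between the hexagons which is
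\begin{itemize}
\item linear on the sides $d_i$;
\item within distance $\eta$ of the linear map on the other three sides;
\item isometric on the parts of those three sides that lie within $\log(1/d_i)$ of an adjacent side $d_i<\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
In Fermi coordinates about a side $d_i<\delta$, the metric is $dt^2+\cosh^2t\,du^2$, with $0\le u\le d_i$. On the strip $0\le t\le\log(1/d_i)$, use the map $(t,u)\mapsto(t,ud_i'/d_i)$.

Remove these strips and their images. As $\delta\to0$, the two remaining regions approach the same member of a compact family. This member is an ideal triangle, or a quadrilateral with two ideal vertices and a finite side of length in $[a_0,1]$ between two right angles. In both cases it is truncated along disjoint horocyclic arcs of length $1/2$. The two regions are therefore related by a $(1+\eta)$-bilipschitz map that is linear on each side.
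\end{proof}

In a right-angled hexagon with alternate sides $x,y,z$, the side $b$ between $x$ and $y$ satisfies
\begin{equation}\label{eq:hex}
\cosh b=\frac{\cosh z+\cosh x\cosh y}{\sinh x\sinh y}.
\end{equation}
So the seams of a good pair of pants have length $2e^{-R/2+O(\eps)}$. For small $\eps$, Lemma \ref{lem:hex} gives a $(1+\eta)$-bilipschitz map between the two members of any double pair of pants, preserving labels and orientation. On each cuff this map is within $\eta$ of a linear map, and it is isometric within $R/2-1$ of both seam endpoints.

\begin{definition}
Take two right-angled hexagons with alternate sides $a_1,d_1,d_2$ and $a_2,d_1,d_2$. The annulus obtained by gluing them along $d_1$ and $d_2$ is a \emph{crown}. One of its boundary components is a closed geodesic, called the \emph{cuff}. The other is a right-angled broken geodesic with four sides, of lengths $a_1,T_1,a_2,T_2$. Here $d_i$ ends on $T_i$.
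\end{definition}

\begin{lemma}\label{lem:crown}
For $a_1,a_2\in[a_0,1]$ and all large $T_1,T_2$, there is a crown with these sides. As $T_1,T_2\to\infty$, it satisfies
\[
d_i^2=(4+o(1))\coth(a_1/2)\coth(a_2/2)\,e^{-T_i},
\]
and its cuff has length $T_1+T_2+2\log\bigl(\sinh(a_1/2)\sinh(a_2/2)\bigr)+o(1)$.
\end{lemma}

\begin{proof}
Let $d_1,d_2\to0$. By \eqref{eq:hex}, the side between $a_j$ and $d_i$ has length $\log(2\coth(a_j/2)/d_i)+o(1)$. The side between $d_1$ and $d_2$ has length $\log(4\cosh^2(a_j/2)/(d_1d_2))+o(1)$. Summing over $j$ gives both formulas. The first one, together with a degree argument, shows that all large pairs $(T_1,T_2)$ occur.
\end{proof}

The next lemma is a version of an observation in \cite[Section 2]{KM12}.

\begin{lemma}\label{lem:chain}
There is a universal $c_0\in(0,1)$ with the following property. Let $\sigma$ be a geodesic segment of length at most $c_0$ in the universal cover of a surface glued from good pants along fitting sides.
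\begin{enumerate}
\item[(a)] If $\sigma$ meets two boundary lines of a lifted pair of pants, these lines are joined by a seam. The intersection points lie within $R/2-3$ of the endpoints of this seam.
\item[(b)] The segment $\sigma$ crosses fewer than $R$ cuffs.
\end{enumerate}
\end{lemma}

\begin{proof}
The central parts of the hexagons converge to parts of an ideal triangle. So a boundary point at distance at least $R/2-3$ from the seams has a definite distance from all other boundary lines. Every other boundary point lies on the strip about a seam, and the only nearby boundary line is the opposite side of that strip. This proves (a).

Let $x_1,\dots,x_n$ be the successive crossings, and orient each cuff so that $\sigma$ crosses it from left to right. Let $t_i^-$ and $t_i^+$ be the signed positions of $x_i$ relative to the seams given by (a) on its left and on its right. The Fermi coordinate $t$ is $1$-Lipschitz, so $|t_{i+1}^--t_i^+|\le d(x_i,x_{i+1})$.

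For $1<i<n$, the difference $t_i^--t_i^+$ is congruent to the shear $s_i$ modulo the half-length of the cuff. Since $|t_i^\pm|\le R/2-3$, it equals $s_i$. Summing gives $(n-2)(1-\eps/R)\le R-6+c_0$, and hence $n<R$.
\end{proof}

\section{The extension theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\Gamma,\Gamma'$ be cocompact discrete groups of isometries of $\HH$. Let $\Lambda\subset\Gamma$ be finitely generated, and let $h$ be a $K$-quasiconformal homeomorphism of $\HH$ with $h\Lambda h^{-1}\subset\Gamma'$. Then for every $K'>K$ there are subgroups of finite index $\Gamma_1\subset\Gamma$ and $\Gamma_1'\subset\Gamma'$, with $\Lambda\subset\Gamma_1$, and a $K'$-quasiconformal homeomorphism $h_1$ of $\HH$ such that
\[
h_1\Gamma_1h_1^{-1}=\Gamma_1'\qquad\text{and}\qquad h_1\lambda h_1^{-1}=h\lambda h^{-1}\quad\text{for all }\lambda\in\Lambda .
\]
\end{theorem}

\begin{proof}
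We may assume that the pair $(\Lambda,h)$ is open. Fix $K<K_1<K'$. Let $k$ be a common multiple of $[\Gamma:\Gamma_0]$ and $[\Gamma':\Gamma_0']$. Let $\ell_0$ be the least translation length of a hyperbolic element of $\Gamma$. Put
\[
a_0=\tfrac14\min(\ell_0,\tfrac12),\qquad c=\min(c_0,a_0/4).
\]
We first choose a small $\eta>0$, then $\eps$ much smaller than $\eta$, then $\delta$ and $1/D$ much smaller than $\eps$. The number $R$ is chosen last, after Step 1. Implied constants do not depend on these choices. The proof has four steps.

\medskip
\emph{Step 1: Enlarging the pair.}

By Lemma \ref{lem:tame}, we may assume that $(\Lambda,h)$ is a tame $K_1$-pair. Let $E\subset\HH/\Lambda$ be a compact set outside which $h$ is conformal.

The mirrors of $\HH/\Lambda$ form a finite graph. So the axis of a reflection in $\Lambda$ is either periodic under $\Lambda$, or has both endpoints in $\Omega(\Lambda)$. Passing to the opposite endpoint is thus an involution on the finite set of orbits of mirror endpoints in $\Omega(\Lambda)$.

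Apply Construction \ref{con:plumb} to two copies of $(\Lambda,h)$. Join each orbit of mirror endpoints in the first copy to the opposite orbit in the second, by a link of kind (b). Add links of kind (a) between the copies, with trivial cosets, whose ends are sufficiently dense in both ideal boundaries.

In the resulting orbifold, no mirror reaches the ideal boundary. Its limit set meets each removed half-disc. So if the ends are dense enough and the half-discs small enough, its convex core contains the $D$-neighbourhoods of both copies of $E$.

We rename the new pair $(\Lambda,h)$. Let $C,C'$ be the convex hulls of the limit sets of $\Lambda$ and $h\Lambda h^{-1}$, and let $P,P'$ be their quotients. We have arranged the following.
\begin{itemize}
\item $P$ and $P'$ are compact orbifolds whose boundaries are nonempty unions of closed geodesics.
\item The map $h$ is $K_1$-quasiconformal. It is $(1+\delta)$-quasiconformal outside a closed $\Lambda$-invariant set $\tilde E\subset C$ at distance at least $D$ from $\partial C$.
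\end{itemize}
By Lemma \ref{lem:near}, $h$ is almost isometric near $\partial C$, and it maps each boundary line close to the corresponding boundary line of $C'$. The errors are as small as we wish compared with $\eps$. In particular,
\[
Z_P=\{(x,x')\in C\times C':d(h(x),x')\le\eta\}
\]
projects onto $C$ and onto $C'$.

\medskip
\emph{Step 2: Making the boundary good.}

Let $\beta$ be a boundary component of $P$, of length $\ell$. Divide it by points $x_j$, $j\in\Z/n$, into $n=2\lceil\ell\rceil$ segments of equal length $a$. Then $a\in[2a_0,1/2]$. Projecting the points $h(x_j)$ to the corresponding component $\beta'$ of $\partial P'$ gives points $x_j'$ with almost the same spacing. Define $T$ by
\[
2T+4\log\sinh(a/2)=2R/k .
\]
Take two copies $P_1,P_2$ of $P$. We join $x_j\in P_1$ to $x_{-j}\in P_2$ by a \emph{rung}, as follows. Choose a lift $\tilde\beta\subset\partial C$ and lifts $\tilde x_j\in\tilde\beta$. By Lemma \ref{lem:conn}, there is $g_j\in\Gamma_0$ such that the common perpendicular of $\tilde\beta$ and $g_j\tilde\beta$ leaves both lines on their outer sides, has length almost $T$, and has endpoints close to $\tilde x_j$ and $g_j\tilde x_{-j}$. This perpendicular is the $j$-th rung.

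Two consecutive rungs and the two boundary segments between them form a right-angled closed broken geodesic. All its turns go the same way, because the $g_j$ and the stabilizer of $\tilde\beta$ in $\Lambda$ preserve orientation. Attach to it the crown given by Lemma \ref{lem:crown}.

Doing this for all $j$ and $\beta$ gives a compact hyperbolic orbifold $Q_1$ whose boundary consists of the cuffs of the crowns. It retracts onto the union of $P_1$, $P_2$ and the rungs. Its holonomy therefore lies in $\Gamma$, and it has a local isometry to $O$. The same construction with $P'$, the points $x_j'$ and the same $T$ gives $Q_1'\to O'$.

By Lemma \ref{lem:crown}, we can arrange that all cuffs of $Q_1$ and $Q_1'$ have length within $2\eps/k$ of $2R/k$. By Lemmata \ref{lem:hex} and \ref{lem:crown}, corresponding crowns are related by $(1+\eta)$-bilipschitz maps. These are within $O(\eta)$ of linear maps on all sides and cuffs.

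Count, with signs, the passages of a loop along the odd-numbered rungs. This defines a homomorphism from the orbifold fundamental group of $Q_1$ to $\Z/k$. It vanishes on the groups of $P_1$ and $P_2$. As $n$ is even, it takes the value $\pm1$ on each cuff. Let $Q\to Q_1$ and $Q'\to Q_1'$ be the associated cyclic covers. They contain copies of $P$ and $P'$. Their boundary curves are $k$-th powers, so they lift to good curves in $S$ and $S'$.

\medskip
\emph{Step 3: Closing up.}

Identify the orbifold fundamental groups of $Q$ and $Q'$ by the construction. Consider the normal subgroup of elements whose two holonomies lie in $\Gamma_0$ and $\Gamma_0'$. Let $N$ be its index, and let $\hat Q,\hat Q'$ be the associated covers. They are compact oriented surfaces, immersed in $S$ and $S'$, and their identification preserves orientation. Each boundary component of $Q$ has $N$ preimages in $\hat Q$, all of degree one.

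Mark a point on each boundary component of $\hat Q$, and mark its image in $\hat Q'$ under the lifted crown map. This gives a family of double sides. By Theorem \ref{thm:KM}(b), every double side fits a double side of some double pair of pants. Attach one such double pair of pants to each boundary component. Repeat this on the new boundary until $\lceil R\rceil$ generations have been attached. We call these generations the \emph{buffer}.

The boundary curves now bound immersed oriented surfaces in $S$ and $S'$. So Proposition \ref{prop:closing} applies. We obtain two closed surfaces with the same gluing pattern, containing $M$ copies of $\hat Q$ and of $\hat Q'$, respectively.

Cut out these copies. A neighbourhood of the boundary in $M$ copies of $\hat Q$ is isomorphic, over $O$, to a neighbourhood of the boundary in $MN$ copies of $Q$. We may therefore glue in $MN$ copies of $Q$ instead. In the same pattern, we glue in $MN$ copies of $Q'$. This restores the mirrors and cone points.

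Let $Y,Y'$ be corresponding components of the result that contain $P$ and $P'$. They are closed orbifolds with local isometries to $O$ and $O'$. Hence $Y=\HH/\Gamma_1$ and $Y'=\HH/\Gamma_1'$ for subgroups of finite index. We choose the developing maps to extend the inclusions of $C$ and $C'$. The common gluing pattern then gives an isomorphism $\theta:\Gamma_1\to\Gamma_1'$ which agrees on $\Lambda$ with conjugation by $h$.

\medskip
\emph{Step 4: Estimating the dilatation.}

The universal cover of $Y$ is divided into convex \emph{tiles}: lifts of copies of $P$, of crowns and of pants. Each tile corresponds to a tile for $Y'$. Let $Z$ be the union of the copies of $Z_P$ and of the graphs of the bilipschitz maps on crowns and pants. This correspondence is invariant under the graph of $\theta$.

At a point shared by two tiles, we call the distance between its images the \emph{jump}. All jumps are $O(\eta)$, since the maps on either side of a wall are within $O(\eta)$ of the same linear map. Call a cuff \emph{ordinary} if it separates two pants. Suppose that a point of an ordinary cuff lies within $R/2-3$ of a seam endpoint. Then both pants maps are translations along the cuff near this point. The jump there is the difference of the two shears, which is less than $2\eps/R$.

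We claim that the jumps along a geodesic segment $\sigma$ of length at most $c$ add up to $O(\eta)$. We may assume that $\sigma$ is transverse to the walls.

First, $\sigma$ meets at most one lift of a copy of $Q$. Indeed, by Lemma \ref{lem:chain}(a) it leaves each pair of pants through a different cuff from the one through which it entered. After leaving $Q$, it therefore moves outwards through the buffer. By Lemma \ref{lem:chain}(b), it cannot pass through the whole buffer.

Second, $\sigma$ meets at most five tiles in that lift of $Q$. Two rungs of a lifted crown are at distance at least $a_0/2$, and the seams of the crowns are far from the copies of $P$. So $\sigma$ meets at most one lift of $P$, and it crosses at most one rung before that lift and one after it.

Third, the remaining crossings form at most two runs of ordinary cuffs. A run with a single cuff contributes $O(\eta)$. In a longer run, Lemma \ref{lem:chain} shows that there are fewer than $R$ crossings, each with a jump less than $2\eps/R$. Such a run contributes at most $2\eps$. This proves the claim. The same argument applies to segments in the universal cover of $Y'$.

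Call $(x,x')\in Z$ \emph{deep} if $x$ lies in a lift of $P$, at distance at least $D/2$ from the boundary of that lift. A point of $C$ that is not deep is at distance at least $D/2$ from $\tilde E$, so $h$ is almost isometric around it. Together with the claim, this shows that $Z$ is $(c,O(\eta))$-isometric at all points that are not deep.

It remains to deal with the deep points. Restrict the Beltrami coefficient of $h$ to $\tilde E$, transport it to all lifts of copies of $P$, and extend it by zero. The result is $\Gamma_1$-invariant. Let $f$ be a homeomorphism of $\HH$ with this coefficient. It is $K_1$-quasiconformal, and $f\Gamma_1f^{-1}$ is a group of isometries. Put
\[
Z_f=\{(f(x),x'):(x,x')\in Z\}.
\]
If $(x,x')$ is not deep, then $f$ is conformal on $B(x,D/2)$. By Lemma \ref{lem:near}, it is within $\eta$ of an isometry around $x$.

If $(x,x')$ is deep, let $h$ denote the copy of $h$ belonging to its tile. Then $hf^{-1}$ is $K_1^2$-quasiconformal on $\HH$ and $(1+\delta)$-quasiconformal on $f(B(x,D/2))$. This set contains a ball about $f(x)$ whose radius tends to infinity with $D$. By Lemma \ref{lem:near}, $hf^{-1}$ is within $\eta$ of an isometry around $f(x)$. Near this point, $Z_f$ is within $\eta$ of the graph of $hf^{-1}$.

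Thus $Z_f$ is $(c/2,O(\eta))$-isometric everywhere. For small $\eta$, Lemma \ref{lem:DE} gives a homeomorphism $g$ of dilatation at most $K'/K_1$ such that $h_1=gf$ induces $\theta$. The maps $h_1$ and $h$ agree on the limit set of $\Lambda$, which is infinite. Hence $h_1$ preserves orientation, and it is $K'$-quasiconformal.
\end{proof}

\section{Finite group actions and real curves}\label{sec:real}

Let $G$ be a finite group. A \emph{$G$-surface} is a closed connected Riemann surface of genus at least two with a faithful action of $G$ by holomorphic or antiholomorphic automorphisms. A \emph{$G$-cover} is an equivariant unramified holomorphic map between $G$-surfaces.

\begin{definition}
A \emph{local type} is a subgroup $H\subset G$ with a faithful representation $H\to\mathrm O(2)$, considered up to conjugation by $\mathrm{SO}(2)$. It \emph{occurs} in a $G$-surface if $H$ fixes a point and acts on the oriented tangent plane there by this representation.
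\end{definition}

A local type that occurs in a $G$-cover of $X$ also occurs in $X$. An equivariant orientation-preserving homeomorphism preserves rotation angles, and hence local types. So equivariantly quasiconformal covers of $X$ and $X'$ can only have local types that are common to $X$ and $X'$. We show that all of these can be retained.

\begin{theorem}\label{thm:equivariant}
Let $X,X'$ be $G$-surfaces on which the same elements of $G$ reverse orientation, and let $K>1$. Then there are $G$-covers $Y\to X$ and $Y'\to X'$ and an equivariant $K$-quasiconformal homeomorphism $Y\to Y'$. They can be chosen so that the local types occurring in $Y$ are exactly those that occur in both $X$ and $X'$.
\end{theorem}

\begin{proof}
Let $\Gamma,\Gamma'$ be the groups of all lifts of elements of $G$ to the universal covers. Let $\varphi:\Gamma\to G$ and $\varphi':\Gamma'\to G$ be the projections, and let $\Gamma_0,\Gamma_0'$ be their kernels.

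For each common local type $v$, with group $H_v$, choose points of $\HH$ lying over fixed points of this type in $X$ and $X'$. The group $H_v$ lifts isomorphically to finite groups $\Lambda_v\subset\Gamma$ and $\Lambda_v'\subset\Gamma'$ that fix these points. Since the types agree, there is an orientation-preserving isometry $h_v$ that conjugates $\Lambda_v$ to $\Lambda_v'$, compatibly with $\varphi$ and $\varphi'$.

Apply Construction \ref{con:plumb} to the tame pairs $(\Lambda_v,h_v)$ and one additional pair $(1,\mathrm{id})$. Join the additional pair to each $v$ by a link of kind (a) with trivial cosets. For each $g\in G$, join it to itself by a link with cosets $\varphi^{-1}(g)$ and $\varphi'^{-1}(g)$. We obtain a $(1+\delta)$-pair $(\Lambda,h)$, where we take $1+\delta<K$.

The group $\Lambda$ is generated by $\Gamma_0$-conjugates of the $\Lambda_v$ and by one element over each $g\in G$. Hence $\varphi(\Lambda)=G$. Checking on generators, we see that $\varphi'(h\lambda h^{-1})=\varphi(\lambda)$ for all $\lambda\in\Lambda$.

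By Theorem \ref{thm:main}, there is a closed $K$-pair $(\Gamma_1,h_1)$ that extends $(\Lambda,h)$. The subgroup
\[
\Gamma_2=\{\gamma\in\Gamma_1:\varphi'(h_1\gamma h_1^{-1})=\varphi(\gamma)\}
\]
has finite index and contains $\Lambda$. Put $\Delta=\Gamma_2\cap\Gamma_0$, so that $\Gamma_2/\Delta=G$. Then $Y=\HH/\Delta$ and $Y'=\HH/h_1\Delta h_1^{-1}$ are $G$-covers of $X$ and $X'$, and $h_1$ descends to an equivariant map between them. Every common local type occurs in $Y$, because $\Gamma_2$ contains a $\Gamma_0$-conjugate of each $\Lambda_v$.
\end{proof}

Now let $G=\Z/2$ act antiholomorphically. The only nontrivial local type is that of a real point.

\begin{corollary}\label{cor:real}
Let $X,X'$ be smooth projective geometrically connected real curves of genus at least two, and let $K>1$. Then there are geometrically connected finite \'etale covers $Y\to X$ and $Y'\to X'$, defined over $\R$, and a $K$-quasiconformal homeomorphism $Y(\mathbb C)\to Y'(\mathbb C)$ that commutes with complex conjugation. If $X$ and $X'$ both have real points, then $Y$ and $Y'$ can be chosen to have real points.
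\end{corollary}

For curves without real points, we pass to the quotients by conjugation and obtain the following.

\begin{corollary}
Any two closed non-orientable hyperbolic surfaces have finite non-orientable covers that are related by a homeomorphism of dilatation arbitrarily close to $1$.
\end{corollary}

\begin{example}
In Corollary \ref{cor:real}, one cannot require that all preimages of real points are real. Let $X,X'$ be the doubles of two hyperbolic pairs of pants, with the cuffs as real loci. Let $\alpha,\alpha'$ be the Hausdorff dimensions of the limit sets of the two pants groups.

If all preimages of real points are real, then the components of $Y(\mathbb C)\setminus Y(\R)$ and $Y'(\mathbb C)\setminus Y'(\R)$ are finite covers of the two pairs of pants. An equivariant $K$-quasiconformal map then lifts to a map that takes one limit set to the other. This map and its inverse are H\"older continuous with exponent $1/K$, so
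\[
K\ge\max(\alpha/\alpha',\alpha'/\alpha).
\]
The dimension tends to $1$ when all cuffs become short, and to $0$ when they have equal lengths tending to infinity. So the right-hand side can be arbitrarily large.
\end{example}

\end{document}
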